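\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cU}{{\cal U}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{A short proof of Gromov's conjecture\\ on non-free isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of De Leo's theorem on the generic openness of the metric inducing operator. It covers the whole range $q>n(n+1)/2$ conjectured by Gromov.
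\end{abstract}

\section{Introduction, main result and notations.}

Fix a smooth manifold $M$ of dimension $n$ and put $s_n=n(n+1)/2$. The metric inducing operator $\cD_{M,q}$ sends a map $f:M\to\R^q$ to the pull-back of the Euclidean metric. All function spaces carry the strong Whitney topology. A map has {\em full 2-rank} if the matrix of its first and second partial derivatives has maximal rank everywhere, and it is {\em free} if these $n+s_n$ vectors are everywhere independent.

By the work of Nash~\cite{Nas56} and Gromov~\cite{Gro86}, $\cD_{M,q}$ is open over the smooth free maps. These require $q\geq n+s_n$, although the equation $\cD_{M,q}(f)=g$ is underdetermined as soon as $q>s_n$. Gromov~\cite{Gro17} proposed the following.

\begin{conjecture*}
For every $q>s_n$, there is an open dense set of smooth maps $M\to\R^q$ on which $\cD_{M,q}$ is an open map.
\end{conjecture*}

Openness over some non-empty sets of non-free maps was obtained by D'Ambra and Loi~\cite{DL07} for $\R^2\to\R^4$ and by De Leo~\cite{DeL10} for $\R^n\to\R^{n+s_n-1}$. For surfaces, Kohlmeier~\cite{Koh26} inverts the linearized operator explicitly under non-degeneracy assumptions. The best general result known to us is due to De Leo~\cite{DeL17}, who followed a suggestion in~\cite{Gro86}, Sec.~2.3.8~(E). It is the second assertion of the theorem that we prove here (see Theorem~\ref{thm:inv} and Corollary~\ref{cor:open}).

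\begin{theorem*}
The conjecture holds. In particular, for $q\geq n+s_n-\sqrt{n/2}+1/2$, the smooth maps $M\to\R^q$ of full 2-rank contain an open dense subset on which $\cD_{M,q}$ is open.
\end{theorem*}

The proof in~\cite{DeL17} passes to a compatibility operator whose coefficients are minors of the 2-jet of $f$. It adapts Gromov's theory of generic underdetermined partial differential operators (PDOs) to a special class containing that operator, and then has to show that the minors are differentially independent. This last step causes the bound on $q$.

We need none of these steps. We study the ideal of the denominators that occur in right inverses of the linearization itself. A dimension count shows that this ideal is not zero (Lemma~\ref{lem:nonzero}). The Leibniz rule produces new denominators from derivatives of old ones (Lemma~\ref{lem:leibniz}). Together with a count on 2-jets (Lemma~\ref{lem:char}), this forces their common zeros to have codimension larger than $n$. We quote only the Nash--Gromov implicit function theorem (as does~\cite{DeL17}), Thom's transversality theorem and textbook facts on affine varieties.

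Three ideas come from~\cite{Gro86}, Sec.~2.3.8: passing to the adjoint, solving for its left inverse by linear algebra and counting, and removing the poles of an inverse in non-characteristic directions (see also~\cite{Gro22}, Sec.~3). The descent on an exponent in Section~\ref{sec:poles} is modelled on the classical proof that the radical of a differential ideal is differential~\cite{Rit50}, and it resembles Kohn's use of multiplier ideals~\cite{Kohn79}. The maximal rank argument in Lemma~\ref{lem:char} is standard for linear spaces of matrices~\cite{Fla62}.

From now on $q>s_n$. The index $i$ runs from $1$ to $q$, the indices $\alpha,\beta$ run from $1$ to $n$ and are summed when repeated, and $\gamma$ is a multi-index. Subscripts on $f$ denote partial derivatives. For a $q$-vector $u$ and covectors $\xi,\eta$ we write
$$
u\cdot df=(u\cdot f_\alpha),\qquad u\cdot d^2f=(u\cdot f_{\alpha\beta}),\qquad
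\xi\odot\eta=(\xi_\alpha\eta_\beta+\xi_\beta\eta_\alpha).
$$
The dot product is extended to $\C^q$ bilinearly.

\section{The linearized PDO and its denominators}

In coordinates, the linearization of $\cD_{M,q}$ at $f$ is
$$
\cL_fu=(f_\alpha\cdot\partial_\beta u+f_\beta\cdot\partial_\alpha u).
$$
The product rule gives two identities, of which the second is Nash's:
\begin{align}
\cL_f(cv)&=c\,\cL_fv+dc\odot(v\cdot df)&&\text{for every function $c$},\label{eq:leibniz}\\
\cL_fu&=-2\,u\cdot d^2f&&\text{if $u\cdot df\equiv0$}.\label{eq:nash}
\end{align}

\begin{definition}
Let $\cU$ be the set of maps whose $\delta$-jets take values in a given open set $\Omega\subset J^\delta(M,\R^q)$. An {\em infinitesimal inverse} of $\cD_{M,q}$ over $\cU$, of order $s$ and defect $\delta$, is a family of linear PDOs $\cE_f$ of order $s$, $f\in\cU$, whose coefficients are smooth functions on $\Omega$ evaluated at $j^\delta f$, and such that $\cL_f\cE_fg=g$ for all symmetric 2-tensors $g$.
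\end{definition}

\begin{theorem}[Nash, Gromov; \cite{Gro86}, Sec.~2.3.2]\label{thm:IFT}
If $\cD_{M,q}$ has an infinitesimal inverse over $\cU$, then it is an open map from $\cU\cap C^\infty(M,\R^q)$ to the space of smooth symmetric 2-tensors.
\end{theorem}

We now treat the derivatives of $f$ as indeterminates. Let $A$ be the ring of complex polynomials in the variables $f^i_\gamma$, $|\gamma|\geq1$. Let $A_r$ be the subring generated by those with $|\gamma|\leq r$, and $J^r$ the complex affine space that has them as coordinates. The $\partial_\alpha$ act on $A$ by the chain rule, and $da=(\partial_\alpha a)\in A^n$.

We call a linear PDO on $\R^n$ {\em universal} if its coefficients lie in $A$. An example is $\cL=\cL_f$. Compositions and formal adjoints of universal PDOs are universal, and identities between them remain true when an actual map $f$ is substituted.

\begin{definition}
A polynomial $a\in A$ is a {\em denominator} if there is a universal PDO $\cR$ with $\cL\cR g=ag$ for all $g$. The set of denominators is denoted by $I$.
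\end{definition}

The set $I$ is an ideal: it is closed under sums, and $\cL\cR(bg)=abg$ for $b\in A$.

\section{Invertibility at a generic jet}

\begin{lemma}\label{lem:nonzero}
$I\neq0$.
\end{lemma}

\begin{proof}
The formal adjoint of $\cL$ acts on symmetric matrices of functions by $\cL^*\sigma=-2\,\partial_\beta(\sigma^{\alpha\beta}f_\alpha)$. Put $k=ns_n$ and $\nu_j=\binom{n+j}{n}$, so that
$$
s_n\nu_{k+1}=\Big(s_n+\frac{k}{k+1}\Big)\nu_k<q\nu_k .
$$
Consider the $q\nu_k$ equations
\begin{equation}\label{eq:system}
\partial^\gamma(\cL^*\sigma)^i(0)=0,\qquad |\gamma|\leq k,\quad i=1,\dots,q.
\end{equation}
They are bilinear in the jet of $f$, which lies in $J^{k+2}$, and the $(k+1)$-jet of $\sigma$, which has $s_n\nu_{k+1}$ components.

For fixed $\sigma$ with $\sigma(0)\neq0$, they are independent linear conditions on $f$. Indeed, the scalar operator $\phi\mapsto\partial_\beta(\sigma^{\alpha\beta}\partial_\alpha\phi)$ sends a homogeneous polynomial $\phi$ of degree $j+2$ to $\sigma^{\alpha\beta}(0)\partial_\alpha\partial_\beta\phi$ plus terms of degree larger than $j$. The leading term can be any homogeneous polynomial of degree $j$, because $\sigma^{\alpha\beta}(0)\partial_\alpha\partial_\beta$ is the transpose of the multiplication by a non-zero quadratic form, which is injective. Hence this operator attains every $k$-jet.

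The solutions $(f,\sigma)$ of~(\ref{eq:system}) with $\sigma(0)\neq0$ therefore form a variety of dimension $\dim J^{k+2}-q\nu_k+s_n\nu_{k+1}<\dim J^{k+2}$. So, for all $f$ outside a proper algebraic subset of $J^{k+2}$, the system~(\ref{eq:system}) implies $\sigma(0)=0$. In other words, as a linear system in the jet of $\sigma$, it keeps its rank when the equations $\sigma^{\alpha\beta}(0)=0$ are added.

The rank of a polynomial matrix at a generic point is its rank over the field of rational functions. Thus each $\sigma^{\alpha\beta}$ is a linear combination of the $\partial^\gamma(\cL^*\sigma)^i$ with coefficients rational in the jet of $f$. Clearing denominators gives $\cM\cL^*\sigma=a\sigma$, with $\cM$ universal and $0\neq a\in A$. Taking adjoints, $\cL\cM^*g=ag$.
\end{proof}

\section{Characteristic covectors}

\begin{definition}
A {\em relation} of a jet in $J^2$ is a pair $(\mu,\lambda)$, with $\mu\in\C^n$ and $\lambda$ a symmetric $n\times n$ matrix, such that $\mu^\alpha f_\alpha+\lambda^{\alpha\beta}f_{\alpha\beta}=0$. A covector $\xi\in\C^n$ is {\em characteristic} at this jet if there is a relation $(\mu,\lambda)\neq0$ with $\lambda\xi=0$.
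\end{definition}

Consider the linear map from $\C^q\times\C^q$ to pairs (covector, symmetric matrix)
$$
S_\xi(u,v)=\big(u\cdot df,\ \xi\odot(v\cdot df)-2\,u\cdot d^2f\big).
$$
The functional $(h,g)\mapsto\mu^\alpha h_\alpha-\frac12\lambda^{\alpha\beta}g_{\alpha\beta}$ kills its image exactly when $(\mu,\lambda)$ and $(\lambda\xi,0)$ are both relations. If $\lambda\xi\neq0$, the second of these already shows that $\xi$ is characteristic. Therefore {\em $\xi$ is non-characteristic if and only if $S_\xi$ is onto}, that is, some minor of $S_\xi$ of size $n+s_n$ is non-zero. In particular this is a Zariski open condition on the jet and $\xi$.

\begin{lemma}\label{lem:leibniz}
Let $c\in I$ and suppose that $dc=e\,\xi$ with $e\in A$, $\xi\in A^n$. Then $e\Delta\in I$ for every minor $\Delta$ of $S_\xi$ of size $n+s_n$.
\end{lemma}

\begin{proof}
Let $\cL\cR g=cg$. By Cramer's rule there are $u,v$, linear in $g$ with coefficients in $A$, such that $S_\xi(u,v)=(0,\Delta g)$. By~(\ref{eq:nash}) and~(\ref{eq:leibniz}),
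$$
\cL(eu)=-2e\,u\cdot d^2f,\qquad \cL(cv-\cR\cL v)=e\,\xi\odot(v\cdot df).
$$
Adding, we get $\cL(eu+cv-\cR\cL v)=e\Delta g$.
\end{proof}

\begin{example}
For plane curves, (\ref{eq:nash}) shows that $c=\det(f',f'')$ is a denominator. Lemma~\ref{lem:leibniz} with $e=1$ then gives $c'\,f'\cdot f'\in I$. So $\cL_f$ has a differential right inverse also near a simple inflection point.
\end{example}

\begin{lemma}\label{lem:char}
The algebraic set $\Sigma\subset J^2$ of jets at which every covector is characteristic has codimension larger than $n$.
\end{lemma}

\begin{proof}
Take a jet in $\Sigma$ and let $K$ be its space of relations. Every map $T_\xi:K\to\C^n$, $(\mu,\lambda)\mapsto\lambda\xi$, has a non-zero kernel. Choose $\xi\neq0$ for which the rank of $T_\xi$ is maximal; since this is a Zariski open condition, we can take $\xi$ with integer entries. Let $0\neq(\mu,\lambda)\in\ker T_\xi$. As $T_{\xi+t\eta}(\mu,\lambda)=t\lambda\eta$, a vector $\lambda\eta\notin\im T_\xi$ would make the rank of $T_{\xi+t\eta}$ larger for small $t\neq0$. Hence
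\begin{equation}\label{eq:image}
\lambda\xi=0,\qquad \im\lambda\subset\im T_\xi .
\end{equation}
There are countably many choices of $\xi$ and of $\rho=\operatorname{rank}\lambda$. So it is enough to fix both and bound the codimension of the set of jets having a non-zero relation that satisfies~(\ref{eq:image}). After a linear change of coordinates, $\xi=dx^n$.

Split the jet into two matrices: $F_1$ has the $n$ columns $f_{\alpha n}$, and $F_0$ has the remaining $s_n$ columns. The last row and column of $\lambda$ vanish, so $(\mu,\lambda)$ is a relation among the columns of $F_0$. If $w\in\im\lambda$, then $w^n=0$, and~(\ref{eq:image}) gives a relation $(\mu',\lambda')$ in which $w$ is the last column of $\lambda'$. That relation says that $2w^\alpha f_{\alpha n}\in\im F_0$. Thus $F_1(\im\lambda)\subset\im F_0$. Now we count.
\begin{itemize}
\item Symmetric matrices of size $n-1$ and rank $\rho$ have codimension $s_{n-1-\rho}\geq n-1-\rho$. So, up to scale, $(\mu,\lambda)$ depends on at most $s_n-n+\rho$ parameters.
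\item Given $(\mu,\lambda)$, the relation imposes $q$ independent linear conditions on $F_0$.
\item Given also $F_0$, whose rank is at most $s_n-1\leq q-2$, the inclusion $F_1(\im\lambda)\subset\im F_0$ imposes at least $2\rho$ independent linear conditions on $F_1$.
\end{itemize}
The codimension is therefore at least $q+2\rho-(s_n-n+\rho)\geq n+1$.
\end{proof}

\section{Common zeros of the denominators}\label{sec:poles}

Let $Z_r\subset J^r$ be the zero set of $I\cap A_r$. We identify a subset of $J^r$ with its preimages in the higher jet spaces, which affects neither codimension nor irreducibility. Then $Z_1\supset Z_2\supset\cdots$.

\begin{theorem}\label{thm:codim}
For some $r$, the set $Z_r$ has codimension larger than $n$.
\end{theorem}

\begin{proof}
Suppose not. Then the codimension of $Z_r$ is eventually a constant $m\leq n$. From then on, each irreducible component of $Z_{r+1}$ of codimension $m$ is one of the finitely many components of $Z_r$. So some $Y$ of codimension $m$ is a component of $Z_r$ for all large $r$. Let $\fp\subset A$ be the prime ideal of $Y$. It contains $I$, so $\fp\neq0$ by Lemma~\ref{lem:nonzero}.

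\smallskip
{\em Step 1. There is $a\in\fp$ such that $da$ is non-characteristic at some point of $Y$.}

Let $\ell$ be the least integer such that $Y$ can be defined by equations in $A_\ell$; since $\fp\neq0$, we have $\ell\geq1$. There are $a\in\fp\cap A_\ell$, an index $i$ and a $\gamma$ with $|\gamma|=\ell$ such that $\partial a/\partial f^i_\gamma\notin\fp$. Otherwise $\fp\cap A_\ell$ would be stable under differentiation in the variables of order $\ell$. By Taylor's formula $Y$ would then be invariant under translations in these variables, against the choice of $\ell$.

For these $a$ and $i$, and for $z\in Y$, put
$$
P_z(\xi)=\sum_{|\gamma|=\ell}\frac{\partial a}{\partial f^i_\gamma}(z)\,\xi^\gamma .
$$
The condition $P_z(\xi)\neq0$ defines a non-empty Zariski open subset of $Y\times\C^n$. So does the condition that $\xi$ be non-characteristic at $z$, because $Y\not\subset\Sigma$ by Lemma~\ref{lem:char}. As $Y$ is irreducible, some pair $(z,\xi)$ satisfies both.

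View $z$ as a Taylor polynomial of degree $\ell+1$ and add $\xi(x)^\ell\eta(x)/\ell!$ to its $i$-th component, where $\eta$ is any covector. The $\ell$-jet is unchanged, so the new jet lies in $Y$. The covector $\xi$ stays non-characteristic: the 2-jet changes only if $\ell=1$, and then by $\xi\odot\eta$, which is annihilated by every $\lambda$ with $\lambda\xi=0$. By the chain rule, the value of $da$ changes by
$$
P_z(\xi)\,\eta+\frac{d}{dt}\Big|_{t=0}P_z(\xi+t\eta)\;\xi .
$$
This linear function of $\eta$ is invertible, since it is the multiplication by $P_z(\xi)$ modulo $\xi$ and sends $\xi$ to $(\ell+1)P_z(\xi)\,\xi$. So we can choose $\eta$ to make $da=\xi$.

\smallskip
{\em Step 2. Descent.}

Fix a large $r$. Multiply $a$ by a polynomial in $A_r$ that vanishes on the other components of $Z_r$ but not on all of $Y$. By the Nullstellensatz a power of the product lies in $I$. Thus
$$
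ba^N\in I\quad\text{for some $N\geq0$ and some $b\in A\setminus\fp$}.
$$
Take such a pair with $N$ minimal. Since $I\subset\fp$, we have $N\geq1$, and
$$
d(ba^N)=a^{N-1}\zeta,\qquad \zeta=a\,db+Nb\,da .
$$
On $Y$ we have $\zeta=Nb\,da$. By Step 1 and irreducibility, there is a point of $Y$ where $b\neq0$ and $da$ is non-characteristic. There $\zeta$ is non-characteristic too, so some minor $\Delta$ of $S_\zeta$ of size $n+s_n$ is not in $\fp$. But Lemma~\ref{lem:leibniz} gives $\Delta a^{N-1}\in I$, which contradicts the minimality of $N$.
\end{proof}

\section{Generic isometric immersions}

\begin{theorem}\label{thm:inv}
For $q>s_n$, the operator $\cD_{M,q}$ has an infinitesimal inverse over a set $\cU$ such that $\cU\cap C^\infty(M,\R^q)$ is open and dense in $C^\infty(M,\R^q)$. The order and the defect depend only on $n$ and $q$.
\end{theorem}

\begin{proof}
Take $r$ as in Theorem~\ref{thm:codim}, let $p_1,\dots,p_t$ generate $I\cap A_r$, and put $a=\sum_j\overline{p_j}\,p_j\in I$, where the bar conjugates the coefficients. Both $a$ and $\cL$ have real coefficients, so after taking real parts we have $\cL\cR g=ag$ with $\cR$ real. The real zeros of $a$ are the real points of $Z_r$. Hence they form a finite union of submanifolds of codimension larger than $n$.

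Choose a countable, locally finite atlas of $M$ and a subordinate partition of unity $\{\chi_j\}$. Let $a_j(f)$ and $\cR_{j,f}$ be $a$ and $\cR$ evaluated on $f$ in the $j$-th chart. Let $B\subset J^r(M,\R^q)$ be the union, over $j$, of the sets of jets based in $\supp\chi_j$ at which $a_j$ vanishes, and put
$$
\cU=\{f:\ j^rf(M)\cap B=\emptyset\}.
$$
The set $B$ is closed, so $\cU$ is open. Moreover $B$ lies in a countable union of submanifolds of codimension larger than $n$. By Thom's transversality theorem (\cite{GG73}, Ch.~II), the $r$-jets of a dense set of smooth maps miss all of them.

For $f\in\cU$ define
$$
\cE_fg=\sum_j\cR_{j,f}\Big(\frac{\chi_j\,g}{a_j(f)}\Big).
$$
The $j$-th term is supported in $\supp\chi_j$, where $a_j(f)$ does not vanish. So $\cE_f$ is a linear PDO on $M$, of order at most that of $\cR$. Its coefficients are smooth functions on the set of $\delta$-jets not lying over $B$, for a $\delta\geq r$ determined by $a$ and $\cR$. Finally, $\cL_f\cE_fg=\sum_j\chi_jg=g$.
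\end{proof}

The maps in $\cU$ are immersions, because $df(X)=0$ implies $(\cL_fu)(X,X)=0$ for all $u$. Theorem~\ref{thm:IFT} now gives the result announced in the introduction.

\begin{corollary}\label{cor:open}
For $q>s_n$, the operator $\cD_{M,q}$ is open over the open dense set $\cU\cap C^\infty(M,\R^q)$. The maps of full 2-rank in this set are open and dense among all smooth maps of full 2-rank, and $\cD_{M,q}$ is open over them. This applies in particular when $q\geq n+s_n-\sqrt{n/2}+1/2$.
\end{corollary}

\begin{proof}
The maps of full 2-rank form an open set, and $n+1/2>\sqrt{n/2}$.
\end{proof}

\begin{remark}
Section~6 of~\cite{DeL17} also asserts that the infinitesimal inverse has order $0$, and deduces a version in finite regularity without loss of derivatives. We do not claim these refinements, and order $0$ is in fact possible only for free maps. Indeed, if $\cE_f$ has order $0$ and $u=\cE_fg$, then $\cL_f(cu)=cg$ for every function $c$. By~(\ref{eq:leibniz}) and~(\ref{eq:nash}), $u\cdot df=0$ and $g=-2\,u\cdot d^2f$. Since $g$ is arbitrary, every relation has $\lambda=0$, and then $\mu=0$ because $f$ is an immersion.
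\end{remark}

\end{document}
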